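\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\Late}{\mathrm{Late}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Knot}{\mathrm{Knot}}
\newcommand{\Heavy}{\mathrm{Heavy}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The jump condition and coalescence of infinite geodesics in all directions in the corner growth model with power-law weights}
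\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Busemann process of planar last passage percolation is conjectured to be a step function of the direction. This conjecture, the jump condition of Janjigian, Rassoul-Agha and Sepp\"al\"ainen, is the last missing input to their description of all infinite geodesics. Among continuous i.i.d.\ weights on $\Z^2$ it has been verified only for the exponential law, by an exact computation. We prove it for non-negative weights with a finite fifth moment whose density satisfies a doubling condition, for example Pareto weights of index greater than five. No assumption is made on the limit shape. The proof reduces the problem to a bound on three disjoint geodesics in a trapezoid, and it gives a polynomial tail for the coalescence time, uniformly over directions. As a consequence we obtain the complete uniqueness and coalescence structure of semi-infinite geodesics in these non-solvable models.
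\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The corner growth model}
In the corner growth model, or planar last passage percolation (LPP), one places i.i.d.\ weights on $\Z^2$ and maximizes the total weight of an up-right path between two points. The maximizers are called geodesics. With exponential weights the model is exactly solvable and belongs to the KPZ class \cite{Joh00}. The same large-scale behaviour is predicted for general continuous weights with more than five moments \cite{BBP07}, but much less can be proved for them. Even the differentiability of the limit shape is recent \cite{JRS26a}; its proof adapts the one for first passage percolation in \cite{OAI26}.

\subsection{Infinite geodesics and the jump condition}
In a fixed direction, semi-infinite geodesics are almost surely unique and they coalesce. Results of this kind go back to \cite{LN96,DH14}, and were obtained for the corner growth model in \cite{GRS17}. Both properties fail in certain random directions, so a global description has to treat all directions on one event.

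Such a description was proposed in \cite{JRS23} in terms of the Busemann process, which records the limiting differences of passage times as a function of the direction. It rests on three inputs. The first is regularity of the shape, now supplied by \cite{JRS26a}. The second is that no direction carries three geodesics from one point. This was proved for exponential weights by Coupier \cite{Cou11}, for the directed landscape by Busani \cite{Bus24}, and for general continuous weights in \cite{JRS26b}.

The third input is the \emph{jump condition}: each increment of the Busemann process changes only by isolated jumps. It is known for exponential LPP \cite{FS20}, Brownian LPP \cite{SS23} and the directed landscape \cite{BSS24}, in each case through the explicit law of the Busemann process. In \cite[Section 1.3]{JRS26b} it is recorded as open for non-solvable weights, and as the subject of work in progress. Without it, the Busemann process might have a continuous part, and geodesics with the same Busemann function might fail to coalesce.

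\subsection{Proving the jump condition via pairs of disjoint geodesics}
Our main result, Theorem \ref{thm:jump}, establishes the jump condition for a class of weights with power-law tails. It is deduced from the quantitative Theorem \ref{thm:tail}.

\medskip\noindent\emph{Sketch of the proof.}
\begin{enumerate}[label=Step \arabic*.,leftmargin=*]
\item If the jump condition fails, then geodesics from two adjacent points merge at arbitrarily late times and continue together. It is enough to show that this has probability $O(n^{-c})$ at times of order $n$.
\item As the target moves, the merging point changes exactly when two geodesics with adjacent starting points and adjacent endpoints are disjoint. Such a pair is detected by a mixed difference $M>0$ of passage times, and these differences telescope. By raising weights along the pair we show that, with few exceptions, $M$ is not very small and the geodesics that cross from one member of the pair to the other do so quickly.
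\item A late merging point then produces a small box from which three disjoint geodesics leave forward in time and three leave backward. They lie in two independent trapezoids with short bases.
\item We treat three disjoint geodesics as two pairs with adjacent endpoints. Summed over directions, each trapezoid then costs $n^{-1/2}$, up to a small power of $n$. The two trapezoids together pay for the $n$ possible times of the box. They must also have nearly the same slope, and this gives the factor $n^{-c}$.
\end{enumerate}

The strategy of Step 4 comes from \cite{Bus24}. There, three disjoint geodesics in a trapezoid are replaced by two pairs with close endpoints, and the resulting two-point bound is summed over directions. That bound uses the Airy line ensemble, which is not available here. Our substitute, Lemma \ref{lem:cap}, counts the places where two interfaces meet. It is a quantitative relative of the discrete Jacobian argument of \cite{JRS26b}. The relation between mixed differences and disjoint geodesics appears for the directed landscape in \cite{BGH22}. Modifying weights near a geodesic is a classical device \cite{BK93}, and it was combined with Harris' inequality in \cite{DEP24} to prove quantitative coalescence in first passage percolation.

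We do not prove the conjecture for light-tailed weights. The power-law tail lets us change a passage time by a power of $n$ at a single vertex, and we rely on this in Sections \ref{sec:bad} and \ref{sec:trap} and in Appendix \ref{app:holder}.

The remainder of this section states the results. Section \ref{sec:pre} collects estimates on passage times. Section \ref{sec:red} carries out Step 1 and derives the theorems from Proposition \ref{prop:main}. Sections \ref{sec:stair}, \ref{sec:bad} and \ref{sec:trap} contain Steps 3, 2 and 4 respectively, and together they prove that proposition. The appendices treat concentration and the regularity of the shape.

\subsection{Main results}
Throughout, the weights $\omega_p\ge0$ are i.i.d.\ with a density $f$, and for some $c_0\in(0,1]$
\begin{equation}\label{eq:H}
\E\,\omega_p^5<\infty,\qquad f(w')\ge c_0f(w)\quad\text{whenever }0\le w\le w'\le 2w+1 .
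\end{equation}
Examples are the Pareto, inverse-gamma, Fr\'echet and log-logistic laws with tail index greater than $5$. A mixture of any bounded, compactly supported density with a small multiple of $(1+w)^{-7}$ also qualifies. The class is therefore dense in total variation among the absolutely continuous laws on $[0,\infty)$.

We use space-time coordinates: the vertex $(x,s)$, with position $x$ and time $s$, is the lattice point $(x,s-x)$. A path steps from $p=(x,s)$ to $p^-=(x,s+1)$ or to $p^+=(x+1,s+1)$. Let $L(p,q)$ be the maximal weight of a path from $p$ to $q$, both endpoints included, and let $\Gamma(p,q)$ be the almost surely unique maximizer. Put $\dir((x,s),(y,t))=(y-x)/(t-s)$. The shape function
\[
g(\xi)=\lim_{n\to\infty}n^{-1}L\big((0,0),(\lfloor\xi n\rfloor,n)\big),\qquad \xi\in[0,1],
\]
is concave and continuous \cite{Mar04}. It is differentiable on $(0,1)$ by \cite{JRS26a}, or by Lemma \ref{lem:holder} below. We write $h=g'$. By \cite[Theorem 2.4]{Mar04}, $h(0+)=\infty$ and $h(1-)=-\infty$. Let $\cU_\xi=\{\zeta:h(\zeta)=h(\xi)\}$. A semi-infinite path $\gamma$ is \emph{directed into} a set if that set contains all limit points of $\gamma(s)/s$.

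\subsubsection*{The Busemann process and Busemann geodesics}
The Busemann process $\{W^{\xi\pm}(p,q):\xi\in(0,1)\}$ is obtained as follows \cite[Theorems 3.4 and 3.5]{JRS26b}. For rational $\xi$ take the limit of $L(p,z)-L(q,z)$ as $z\to\infty$ in direction $\xi$. Then take right ($+$) and left ($-$) limits in $\xi$. Each $W=W^{\xi\pm}$ satisfies
\begin{equation}\label{eq:coc}
W(p,q)+W(q,z)=W(p,z),\qquad W(p,p^-)\wedge W(p,p^+)=\omega_p,
\end{equation}
and $W^{\xi\pm}(p^-,p^+)$ is monotone in $\xi$. Let $\Xi=\{\xi:W^{\xi-}\ne W^{\xi+}\}$.

The path $\gamma_p^{\xi\pm}$ starts at $p$ and always takes the step with the smaller $W^{\xi\pm}$-increment. Ties are broken to the right for $+$ and to the left for $-$. By \eqref{eq:coc} it is a geodesic. If $\gamma_p^{\xi\pm}$ and $\gamma_q^{\xi\pm}$ (same sign) meet at $v$, then they coalesce and
\begin{equation}\label{eq:WL}
W^{\xi\pm}(p,q)=L(p,v)-L(q,v).
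\end{equation}
We use the following known results.

\begin{theorem}\label{thm:known}
The following hold on one event of probability one.
\begin{enumerate}[label=\normalfont(\roman*)]
\item \cite[Theorem 2.1(iii)]{GRS17} For each rational $\xi$ there is exactly one geodesic directed into $\cU_\xi$ from each vertex, and these geodesics coalesce.
\item \cite[Section 2.3]{JRS23} For all $\xi$ and $p$, the path $\gamma_p^{\xi\pm}$ is directed into $\cU_\xi$. On finite time intervals, $\gamma_p^{\zeta\pm}$ converges to $\gamma_p^{\xi+}$ as $\zeta\downarrow\xi$ and to $\gamma_p^{\xi-}$ as $\zeta\uparrow\xi$.
\item \cite[Theorems 3.5(e) and 4.2(c)]{JRS26b} Every semi-infinite geodesic, other than the rays of direction $0$ and $1$, is directed into some $\cU_\xi$. The only geodesics from $p$ directed into $\cU_\xi$ are $\gamma_p^{\xi-}$ and $\gamma_p^{\xi+}$.
\end{enumerate}
\end{theorem}

Our results are as follows. All of them assume \eqref{eq:H} and nothing else.

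\begin{theorem}[The jump condition]\label{thm:jump}
Almost surely, for all $p,q$ and every compact interval $I\subset(0,1)$, the function $\xi\mapsto W^{\xi+}(p,q)$ is a step function with finitely many jumps in $I$.
\end{theorem}

\begin{theorem}\label{thm:tail}
For every compact interval $I\subset(0,1)$ there are $C,c>0$ such that the following holds with probability at least $1-Cn^{-c}$. Whenever two semi-infinite geodesics from $(0,0)$ and $(1,0)$ are directed into $I$ and coalesce, they do so before time $n$.
\end{theorem}

Together with Theorem \ref{thm:known}, these results complete the picture.

\begin{theorem}\label{thm:pic}
Almost surely, the following hold for all $\xi\in(0,1)$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $\xi\notin\Xi$, then there is exactly one geodesic directed into $\cU_\xi$ from each vertex, and all of these coalesce.
\item If $\xi\in\Xi$, then there are exactly two from each vertex $p$, namely $\gamma_p^{\xi-}$ and $\gamma_p^{\xi+}$. Any two with the same sign coalesce. Any two with opposite signs eventually separate for good.
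\end{enumerate}
\end{theorem}

Thus $\Xi$ is exactly the set of directions in which two geodesics split at some vertex, that is, the set of directions of competition interfaces. For our weights this confirms the expectation stated in \cite[Remark 4.5]{JRS26b}.

\subsection*{Notation}
For a path $\gamma$, we write $\gamma(s)$ both for its position and for its vertex at time $s$. Constants $C,c$ may depend on $f$ and on the fixed parameters $H$ and $\delta$ introduced below. The integers $n$ and $T$ are always large. An event has \emph{overwhelming probability} if its complement has probability $O(n^{-j})$ for every $j$.

\section{Properties of passage times and geodesics}\label{sec:pre}

By uniqueness, two geodesics intersect in an interval of times, and geodesics with ordered endpoints are ordered. For a terminal time $T$ and $a<b$, put
\[
D_{a,b}(p)=L(p,(a,T))-L(p,(b,T)),\qquad D_y=D_{y,y+1},
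\]
at those vertices $p$ that reach both targets. Exchanging the tails of crossing paths gives the standard monotonicity
\begin{equation}\label{eq:mono}
\begin{gathered}
\text{at a fixed time, $D_{a,b}$ is non-increasing from left to right;}\\
\text{it is non-decreasing along geodesics to $(a,T)$ and non-increasing along those to $(b,T)$.}
\end{gathered}
\end{equation}

\subsection{Raising weights}
Iterating \eqref{eq:H} gives a constant $A\ge1$ such that
\begin{equation}\label{eq:A}
\P(w\le\omega_p\le2w)\ge w^{-A}\qquad\text{for all large }w .
\end{equation}

\begin{lemma}\label{lem:raise}
Let $V_1,\dots,V_j$ be disjoint sets of one or two vertices. For $t\in\R^j$, obtain $\omega^t$ by adding $t_i$ to each weight in $V_i$. Let $\sigma,\nu>0$, and let $E,E'$ be events such that
\begin{enumerate}[label=\normalfont(\roman*),nosep]
\item if $\omega\in E$, then all weights in $\bigcup V_i$ are at least $\sigma-1$, and $\omega^t\in E'$ for all $t\in[0,\sigma]^j$;
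\item for every $\omega$, the set $\{t:\omega^t\in E\}$ has Lebesgue measure at most $\nu$.
\end{enumerate}
Then $\P(E)\le c_0^{-2j}\nu\sigma^{-j}\P(E')$.
\end{lemma}
\begin{proof}
For $t\in[0,\sigma]^j$, assumption \eqref{eq:H} and a translation give $\P(E)\le c_0^{-2j}\P(\omega\in E',\,\omega^{-t}\in E)$. Integrate over $t$.
\end{proof}

\begin{lemma}\label{lem:heavy}
Fix $p,q$, and assign to each path $\gamma$ from $p$ to $q$ a set $V(\gamma)$ of $r$ of its vertices. For large $r$, the probability that all weights in $V(\Gamma(p,q))$ are less than $r^{1/(2A)}$ is at most $e^{-\sqrt r}$.
\end{lemma}
\begin{proof}
Given the weights off $\gamma$, the event $\{\Gamma(p,q)=\gamma\}$ is increasing in the weights on $\gamma$. By Harris' inequality and \eqref{eq:A}, the probability in question, conditioned on this event, is at most $(1-r^{-1/2})^r$.
\end{proof}

\subsection{The shape function}
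The next two lemmas are proved in the appendices. Let $\cB_n=[-20n,20n]\times[0,4n]$ and $\Phi=\sqrt n\log^2n$. Let $\cL_n$ be the event that all weights in $\cB_n$ are at most $n^{0.45}$. Let $\cG_n\subset\cL_n$ be the event that, in addition,
\[
\big|L(p,q)-(t-s)\,g(\dir(p,q))\big|\le\Phi
\]
for all $p,q\in\cB_n$ at times $s<t$ that are joined by a path.

\begin{lemma}\label{lem:conc}
The event $\cL_n^c\cup\cG_n$ has overwhelming probability, and $\P(\cG_n^c)\le Cn^{-1/4}$.
\end{lemma}

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,1]$ such that $g$ is differentiable and $h$ is $\alpha$-H\"older on compact subsets of $(0,1)$.
\end{lemma}

Fix $H>0$ and set
\[
\rho_0=(\Phi/n)^{1/(1+\alpha)},\qquad \eta=\rho_0^\alpha=\frac{\Phi}{n\rho_0}.
\]
Then $\rho_0\ge n^{-1/2}$ and $\eta\le n^{-\alpha/5}$. The following lemma takes the place of a curvature assumption.

\begin{lemma}\label{lem:slope}
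Assume $\cG_n$. Let $p,q\in\cB_n$ have times $0$ and $T\in[3n,4n]$, and let $v\in\Gamma(p,q)$ have time $s\in[n/2,5n/2]$. Let $J$ be the closed interval with endpoints $\dir(p,v)$ and $\dir(v,q)$; it contains $\dir(p,q)$.
\begin{enumerate}[label=\normalfont(\roman*),nosep]
\item For $\rho>0$, the oscillation of $h$ on $\{\xi\in J:\operatorname{dist}(\xi,\partial J)\ge\rho\}$ is at most $C\Phi/(n\rho)$.
\item If $|h|\le H+2$ at some point of $J$, then $J\subset(0,1)$ and the oscillation of $h$ on $J$ is at most $C\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $L(p,q)\le L(p,v)+L(v,q)$, we have
\[
g(\dir(p,q))-\tfrac sT\,g(\dir(p,v))-\tfrac{T-s}T\,g(\dir(v,q))\le3\Phi/T .
\]
The left side is the integral, against the positive measure $-dh$, of a tent function on $J$ whose two slopes have absolute values $s/T$ and $1-s/T$. This function is at least $\operatorname{dist}(\cdot,\partial J)/8$, which proves (i). For (ii), take $\rho=\rho_0$ in (i). On the two end pieces, which have length at most $\rho_0$, apply Lemma \ref{lem:holder} in a neighbourhood of the compact set $\{|h|\le H+3\}$.
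\end{proof}

\section{Reducing the problem to a bound on late merging}\label{sec:red}

Let $\Late_n(x)$ be the following event. For some vertex $q$ at time $4n$, the first common vertex $v$ of $\Gamma((x,0),q)$ and $\Gamma((x+1,0),q)$ has time in $[n,2n)$, and $|h(\dir((x,0),v))|\le H$.

\begin{proposition}\label{prop:main}
For every $H>0$ there are $C,c>0$ such that $\P(\Late_n(0))\le Cn^{-c}$.
\end{proposition}

The proof occupies Sections \ref{sec:stair}--\ref{sec:trap}. We first derive the theorems from it.

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Take $H=1+\max_I|h|$. With probability at least $1-Cn^{-c}$, the event $\cG_N\setminus\Late_N(0)$ holds for all dyadic $N\ge n/2$. Work on this event, and let $\gamma$ be a geodesic from $(0,0)$ directed into $I$.

By Lemma \ref{lem:slope}(ii), if $|h(\gamma(4N)/4N)|\le H$, then $h(\gamma(s)/s)$ differs from $h(\gamma(4N)/4N)$ by at most $CN^{-\alpha/5}$ for all $s\in[N,2N]$. These errors are summable over dyadic $N$. Downward induction from very large $N$ therefore gives $|h(\gamma(s)/s)|\le H$ for all $s\ge n$. If a geodesic from $(1,0)$ coalesced with $\gamma$ at a time $s\ge n$, then $\Late_N(0)$ would occur for the dyadic $N$ with $N\le s<2N$.
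\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
For rational $\zeta$, let $v^\zeta_p$ be the coalescence point of the geodesics from $p^-$ and $p^+$ given by Theorem \ref{thm:known}(i). The set $\bigcup_{\zeta\in I}\cU_\zeta$ is a compact subinterval of $(0,1)$. By Theorem \ref{thm:tail}, almost surely, for all $p$ and $I$,
\begin{equation}\label{eq:finite}
\{v_p^\zeta:\zeta\in I\cap\mathbb Q\}\quad\text{is finite.}
\end{equation}
By \eqref{eq:WL} and right-continuity, the monotone function $\xi\mapsto W^{\xi+}(p^-,p^+)$ takes finitely many values on each compact interval. By \eqref{eq:coc}, each $W^{\xi+}(p,q)$ is determined by the weights and finitely many such increments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pic}]
By \eqref{eq:finite} there are rationals $\zeta\downarrow\xi$ along which $v_p^\zeta$ is constant. By Theorem \ref{thm:known}(ii), the $\xi+$ geodesics from $p^-$ and $p^+$ both contain this vertex, so they coalesce. As $p$ is arbitrary, all $\xi+$ geodesics coalesce. The same holds for $\xi-$.

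Let $\xi\notin\Xi$. By Theorem \ref{thm:jump}, $W^{\zeta\pm}(p^-,p^+)$ is constant for $\zeta$ near $\xi$. The constant is not zero, since a tie in a rational direction would contradict Theorem \ref{thm:known}(i). Hence $\gamma_p^{\xi-}=\gamma_p^{\xi+}$ for all $p$, and (i) follows from Theorem \ref{thm:known}(iii).

Let $\xi\in\Xi$. If a $\xi-$ geodesic and a $\xi+$ geodesic met infinitely often, they would coalesce, and then so would the two families. By \eqref{eq:WL} this would give $W^{\xi-}=W^{\xi+}$. Part (ii) now follows from Theorem \ref{thm:known}(iii).
\end{proof}

\section{From a late merging point to pairs of disjoint geodesics}\label{sec:stair}

Fix $T\in[3n,4n]$. Write $L(x,y)$ and $\Gamma(x,y)$ when the endpoints are $(x,0)$ and $(y,T)$. Define
\begin{align*}
v(x,y)&=\text{the first common vertex of $\Gamma(x,y)$ and $\Gamma(x+1,y)$},\\
u(x,y)&=\text{the last common vertex of $\Gamma(x,y)$ and $\Gamma(x,y+1)$},
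\end{align*}
and, for $0<y-x<T$,
\begin{equation}\label{eq:M}
\begin{aligned}
M(x,y)&=L(x,y)+L(x+1,y+1)-L(x,y+1)-L(x+1,y)\\
&=D_y(x,0)-D_y(x+1,0)\ \ge\ 0 .
\end{aligned}
\end{equation}
We call $(x,y)$ a \emph{disjoint pair} if $\Gamma(x,y)$ and $\Gamma(x+1,y+1)$ are disjoint.

\begin{lemma}\label{lem:pair}
$(x,y)$ is a disjoint pair if and only if $M(x,y)>0$. If it is not a disjoint pair, then $v(x,y)=v(x,y+1)$ and $u(x,y)=u(x+1,y)$.
\end{lemma}
\begin{proof}
If the two geodesics meet, exchanging their tails gives $M\le0$. Conversely, $\Gamma(x,y+1)$ and $\Gamma(x+1,y)$ always share a vertex $w$. If $M=0$, exchanging their tails at $w$ produces $\Gamma(x,y)$ and $\Gamma(x+1,y+1)$. All four geodesics then pass through $w$, and the remaining claims follow.
\end{proof}

For a disjoint pair, $\Gamma(x,y+1)$ leaves the left geodesic at $u(x,y)$ and joins the right one at $v(x,y+1)$. We call this piece the \emph{right bridge}. The \emph{left bridge} is the piece of $\Gamma(x+1,y)$ from $u(x+1,y)$ to $v(x,y)$. Set
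\[
\delta=\frac{\alpha}{10(12A+13)},\qquad \ell=\lceil(4n)^\delta\rceil,\qquad K=\lceil\log^2n\rceil .
\]
A disjoint pair is \emph{good} if $M>T^{-\delta}$ and both bridges have duration at most $T^\delta$. Otherwise it is \emph{bad}. Let $\Bad_T$ be the number of bad pairs with $0\le x\le4n$ and $|h((y-x)/T)|\le H+1$.

A \emph{scale} is a number $\rho=2^j\rho_0\le\rho_1$ with $j\ge0$, where $\rho_1=\rho_1(H)$ is a small constant fixed in Section \ref{sec:trap}. Put $\lambda_\rho=\Phi/(n\rho)\le\eta$. A direction $\xi$ is \emph{$\rho$-flat} if the oscillation of $h$ on $[\xi-100\rho,\xi+100\rho]$ is at most $C_1\lambda_\rho$. Here $C_1$ is a large constant determined by Lemmas \ref{lem:holder} and \ref{lem:slope}.

\begin{definition}\label{def:knot}
A \emph{knot} is a quadruple $x<x'$, $y<y'$ with the following properties.
\begin{enumerate}[label=(K\arabic*)]
\item The pairs $(x,y)$, $(x,y')$ and $(x',y')$ are good, and
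\[
v(x,y+1)=v(x,y')=:v,\qquad u(x+1,y')=u(x',y')=:u .
\]
Moreover $v\in[0,4n]\times[2n/3,7n/3]$. We denote the time of $v$ by $b$.
\item At times within $\ell+1$ of $b$, all weights on or between $\Gamma(x,y)$ and $\Gamma(x'+1,y'+1)$ are at most $\ell$.
\item Put $\xi=\dir(v,(y,T))$ and $\zeta=\dir((x',0),v)$. Then $|h(\xi)|,|h(\zeta)|\le H+1$ and $|h(\xi)-h(\zeta)|\le C_1\eta$.
\item There are scales $\rho,\rho'$ with $y'-y\le4\rho n$ and $x'-x\le4\rho'n$, such that all directions within $\rho_0$ of $\xi$ are $\rho$-flat and all directions within $\rho_0$ of $\zeta$ are $\rho'$-flat.
\end{enumerate}
Let $\Knot_T$ be the number of knots.
\end{definition}

Let $\cN_n$ be the event that no square of side $20K\ell$ in $\cB_n$ contains more than $\log n$ weights exceeding $\ell$. Its complement has probability at most $Cn^2(CK^2\ell^{-3})^{\log n}$, so $\cN_n$ has overwhelming probability.

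\begin{lemma}\label{lem:stair}
On $\cG_n\cap\cN_n$, for every $T\in[3n,4n]$,
\[
\#\{0\le x<n:\Late_n(x)\text{ occurs}\}\le2K\,\Bad_T+K\,\Knot_T .
\]
\end{lemma}
\begin{proof}
\emph{The staircase.} Suppose $\Late_n(x_1)$ occurs, with merging point $v_1$. Restricting the two geodesics to $[0,T]$ shows that $v_1=v(x_1,y)$ for some $y$. Let $y_1<y$ be maximal such that $(x_1,y_1)$ is a disjoint pair. Given $(x_i,y_i)$, let $y_{i+1}>y_i$ be minimal such that $(x_i,y_{i+1})$ is a disjoint pair. Then let $x_{i+1}>x_i$ be minimal such that $(x_{i+1},y_{i+1})$ is one. We stop at the first bad pair, or on reaching $(x_K,y_K)$.

Put $u_i=u(x_i,y_i)$ and $v_i=v(x_i,y_i+1)$. By Lemma \ref{lem:pair} this agrees with the earlier $v_1$, and
\[
v(x_i,y)=v_i\ \text{ for }y_i<y\le y_{i+1},\qquad u(x,y_{i+1})=u_{i+1}\ \text{ for }x_i<x\le x_{i+1}.
\]
So the right bridge of $(x_i,y_i)$ runs from $u_i$ to $v_i$, and the left bridge of $(x_i,y_{i+1})$ runs from $u_{i+1}$ to $v_i$. As long as the pairs are good, all these vertices lie within $2K\ell$ of $v_1$.

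Each move of the construction scans geodesics that share one endpoint and one of the vertices $v_i,u_{i+1}$. By Lemma \ref{lem:slope}(ii), the value $h((y-x)/T)$ changes by $O(\eta)$ during a move. Its absolute value thus stays below $H+O(K\eta)\le H+\frac12$. In particular the scan never reaches direction $0$ or $1$, so all the required pairs exist. If we stop at a bad pair, that pair is counted by $\Bad_T$.

\emph{Finding a knot.} Suppose all the pairs are good. Then $(x_i,x_{i+1},y_i,y_{i+1})$ satisfies (K1) for each $i<K$. The numbers $\xi_i=\dir(v_1,(y_i,T))$ increase with $i$, and the numbers $\zeta_i=\dir((x_i,0),v_1)$ decrease. Let $i_0=\lfloor K/2\rfloor$. If $\zeta_{i_0}\le\xi_{i_0}$, then $\xi_i,\zeta_i\in[\zeta_K,\xi_K]$ for all $i\ge i_0$. Otherwise $\xi_i,\zeta_i\in[\xi_1,\zeta_1]$ for all $i\le i_0$.

Apply Lemma \ref{lem:slope} to $u_K\in\Gamma(x_K,y_K)$ in the first case and to $u_1\in\Gamma(x_1,y_1)$ in the second. Since $K\ell/n=o(\rho_0)$, the $\rho_0$-neighbourhood $J^+$ of the resulting interval $J$ contains $\xi_i$ and $\zeta_i$ for at least $i_0$ consecutive indices. By Lemma \ref{lem:slope}(ii) and Lemma \ref{lem:holder}, (K3) holds for these indices.

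Make a Whitney decomposition of $J^+$ into $O(\log n)$ intervals. Each interval has length at most some scale $\rho$, and either $\rho=\rho_0$ or the interval is at distance at least $103\rho$ from the complement of $J$. Every direction within $2\rho_0$ of such an interval is $\rho$-flat. This follows from Lemma \ref{lem:holder} when $\rho=\rho_0$, and from Lemma \ref{lem:slope}(i) otherwise. The monotone sequences $\xi_i$ and $\zeta_i$ change interval only $O(\log n)$ times. Hence (K4) fails for only $O(\log n)$ of our indices.

Finally, $\Gamma(x_{i+1}+1,y_{i+1}+1)\le\Gamma(x_{i+2},y_{i+2})<\Gamma(x_{i+3},y_{i+3})$ at all times. So each vertex lies in the region of (K2) for at most three values of $i$. All these regions lie in one square of side $20K\ell$. On $\cN_n$, (K2) therefore fails for at most $3\log n$ indices. Since $K\ge\log^2n$, some index gives a knot.

\emph{Counting.} The staircase can be retraced from any of its pairs. So a bad pair or a knot, together with its place in the staircase, determines $x_1$.
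\end{proof}

\section{Upper bound on the probability of a bad pair}\label{sec:bad}

\begin{proposition}\label{prop:bad}
There is $\kappa>0$ such that, for all $x,y$,
\[
\P\big((x,y)\text{ is a bad pair}\big)\le T^{-\kappa}\,\E M(x,y)+T^{-10}.
\]
Consequently $\E\,\Bad_T\le Cn^{1-\kappa}$.
\end{proposition}

Fix $x,y$, and write $M=M(x,y)$, $\gamma_1=\Gamma(x,y)$ and $\gamma_2=\Gamma(x+1,y+1)$. Let $\psi(s)$ be the maximal weight of a path from $(x,0)$ that first meets $\gamma_2$ at time $s$ and then follows $\gamma_2$ to its end. Put
\[
S(R)=\{s:\psi(s)\ge L(x,y+1)-R\}.
\]
Define $S'(R)$ symmetrically, using paths from $(x+1,0)$ that join $\gamma_1$. Given an integer $r\ge1$, \emph{block} $k$ is the time interval $[kr,(k+1)r)\cap\Z$. Given also $\sigma\ge1$, let $\Heavy$ be the event that both $\gamma_1$ and $\gamma_2$ have a weight of at least $\sigma-1$ in every block contained in $[0,T]$.

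\begin{lemma}\label{lem:few}
For each $\epsilon>0$ there is $m$ such that, uniformly in $x,y,r,\sigma$ and $0<R\le\sigma T^{-\epsilon}$,
\[
\P\big(\Heavy,\ S(R)\text{ meets more than $m$ blocks}\big)\le T^{-20}.
\]
The same holds for $S'(R)$.
\end{lemma}
\begin{proof}
Let $j=\lceil22/\epsilon\rceil$ and $m=2^{j+1}$. On the event in question, $S(R)$ meets more than $2^j$ blocks of one parity. Number the blocks of this parity consecutively and mark those that meet $S(R)$.

Start from a dyadic interval of length at most $2T$ that contains all the marks. Pass repeatedly to a half with the most marks, until one index remains. At least $j$ of the discarded halves contain a mark. Choose $j$ of them, together with the final index. This gives ordered unions of blocks $J_0<\dots<J_j$, each meeting $S(R)$. Between $J_{i-1}$ and $J_i$ there is a block $Q_i$ of the other parity, and we take the first one. The family $(J_i)$ is determined by the parity, the final index and $j$ dyadic levels. So there are at most $CT(C\log T)^j$ possible families.

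Fix a family and put $X_i=\max_{s\in J_i}\psi(s)$. For a path $\gamma$ and vertices $p_1,\dots,p_j$, let $E'$ be the event that $\gamma_2=\gamma$ and that $p_i$ is its heaviest vertex in $Q_i$ for each $i$. Let $E\subset E'$ require in addition that $\omega_{p_i}\ge\sigma-1$, that the $X_i$ are finite, and that $|X_i-X_{i-1}|\le R$ for all $i$.

Raising the weights $\omega_{p_i}$ preserves $E'$. With $\gamma$ fixed, adding $t$ to $\omega_{p_i}$ adds $t$ to $X_0,\dots,X_{i-1}$ and leaves $X_i,\dots,X_j$ unchanged. Lemma \ref{lem:raise} therefore applies with $\nu=(2R)^j$, and gives $\P(E)\le C^jT^{-\epsilon j}\P(E')$. The events $E'$ are disjoint. Sum over them, and then over the families.
\end{proof}

We apply this with two choices of parameters $r,\sigma,\tau,\mu$ and of an event $\cA$.
\begin{description}
\item[Case I.] $r=\sigma=1$, $\tau=T^{-\delta'/2}$ and $\mu=T^{-\delta'}$, where $\delta'>0$ is arbitrary and fixed. Here $\cA=\{0<M\le\mu\}$.
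\item[Case II.] $r=\lceil T^{\delta/2}\rceil$, $\sigma=r^{1/(2A)}$, $\tau=\sigma^{1/2}$ and $\mu=\sigma^{1/4}$. Here $\cA$ is the event that $0<M\le\mu$ and the right bridge has duration greater than $T^\delta$.
\end{description}

\begin{lemma}\label{lem:rel}
In both cases, $\P(\cA)\le C(\mu/\tau)\,\P(M>0)+T^{-15}$. In Case I the constant may depend on $\delta'$.
\end{lemma}
\begin{proof}
Take $m$ from Lemma \ref{lem:few} with $R=2\tau$. Let $\cR$ be the event that $\Heavy$ holds and that each of $S(2\tau)$ and $S'(2\tau)$ meets at most $m$ blocks. By Lemmas \ref{lem:heavy} and \ref{lem:few}, $\P(\cR^c)\le3T^{-20}$.

To an index $k$ we attach vertices $p_1\in\gamma_1$ and $p_2\in\gamma_2$. In Case I, $p_1=\gamma_1(k)$ and $p_2=\gamma_2(k-1)$. In Case II, $p_i$ is the heaviest vertex of $\gamma_i$ in block $k$. Let $b$ be the time at which the right bridge ends. Call $k$ \emph{usable} if
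\begin{enumerate}[label=(\alph*),nosep]
\item $\omega_{p_1},\omega_{p_2}\ge\sigma-1$, and $b$ lies within $2m+2$ blocks of block $k$;
\item $\Gamma(x,y+1)$ avoids $p_1$ and $p_2$;
\item no path from $\{x,x+1\}\times\{0\}$ to $\{y,y+1\}\times\{T\}$ through both $p_1$ and $p_2$ has weight within $\tau$ of the passage time between its endpoints.
\end{enumerate}

\emph{On $\cA\cap\cR$ a usable index exists.} In Case I take $k=b$. Then (a) and (b) are clear. The bridge enters $\gamma_2$ from the left, so the positions satisfy $\gamma_2(b-1)=\gamma_2(b)>\gamma_1(b)$. Hence no path contains both $p_1$ and $p_2$, and (c) holds.

In Case II, consider the last $2m+1$ full blocks before time $b$. They lie strictly inside the time span of the bridge, so (a) and (b) hold for each of them. Choose one that meets neither $S(2\tau)$ nor $S'(2\tau)$. Suppose a path from $(\bar x,0)$ to $(\bar y,T)$ violates (c), and that it visits $p_1$ first. Replace its part before $p_1$ by $\gamma_1$ and its part after $p_2$ by $\gamma_2$. Since $p_i\in\gamma_i$, the new path has weight at least
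\[
L(\bar x,\bar y)-\tau+\big[L(x,y)-L(\bar x,y)\big]+\big[L(x+1,y+1)-L(x+1,\bar y)\big].
\]
This equals $L(x,y+1)-\tau$ if $(\bar x,\bar y)=(x,y+1)$, and $L(x,y+1)+M-\tau$ in the other three cases. The new path first meets $\gamma_2$ in block $k$, so that block meets $S(\tau)$, a contradiction. If the path visits $p_2$ first, the symmetric argument shows that block $k$ meets $S'(\tau)$.

\emph{The perturbation.} Fix $k$, two disjoint paths, and vertices $p_1,p_2$ on them. Let $F$ be the event that these paths are $\gamma_1,\gamma_2$ and that $p_1,p_2$ are the vertices attached to $k$. Put
\[
E=F\cap\cA\cap\{k\text{ is usable}\},\qquad E'=F\cap\{S(2\tau)\text{ meets a block within $2m+2$ of block }k\}.
\]
Let $\omega\in E$, and add $t\in[0,\tau]$ to both $\omega_{p_1}$ and $\omega_{p_2}$. Each $\gamma_i$ gains $t$. Only paths through both vertices gain more, and by (c) they remain suboptimal. So $F$ still holds. Also $L(x,y+1)$ grows by at most $2\tau$, so the old time $b$ lies in the new set $S(2\tau)$. Thus $\omega^t\in E'$.

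By (b) and (c), on $E$ we have
\[
M=\sum_{p\in\gamma_1\cup\gamma_2}\omega_p-L'(x,y+1)-L''(x+1,y),
\]
where $L'$ uses only paths that avoid $p_1$ and $p_2$, and $L''$ uses only paths that contain at most one of them. Along any line $t\mapsto\omega^t$, the right side increases at rate at least $1$. Since $0<M\le\mu$ on $E$, Lemma \ref{lem:raise} gives $\P(E)\le C(\mu/\tau)\P(E')$.

The number of events $E'$ that occur is zero if $M=0$. It is at most $m(4m+5)$ on $\cR$, and at most $T+1$ always. Summing over $k$, the paths and the vertices proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bad}]
Case I and Markov's inequality give $\P(M>0)\le T^{\delta'}\E M+\frac12\P(M>0)+T^{-15}$. Hence, for every $\delta'>0$ and all large $T$,
\begin{equation}\label{eq:twoarm}
\P(M>0)\le2T^{\delta'}\,\E M+2T^{-15}.
\end{equation}
A bad pair lies in the event of Case I with $\delta'=\delta$, or in the event of Case II or its mirror image, or else $M$ exceeds the value $\mu$ of Case II. The last event has probability at most $\E M/\mu$. For the others, combine Lemma \ref{lem:rel} with \eqref{eq:twoarm} for a sufficiently small $\delta'$. This proves the first claim.

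Let $F_T(y)=\E L(0,y)$. Then
\begin{equation}\label{eq:concave}
\E M(0,y)=2F_T(y)-F_T(y-1)-F_T(y+1)\ge0 .
\end{equation}
So $F_T$ is concave, and $0\le F_T\le CT$. Its increments are therefore bounded when $y/T$ stays in a compact subinterval of $(0,1)$. The sum of \eqref{eq:concave} over such $y$ telescopes and is $O(1)$. The second claim follows by translation invariance.
\end{proof}

\section{Upper bound on three disjoint geodesics in a trapezoid}\label{sec:trap}

A \emph{frame of type} $(\rho,k)$ consists of a window $[z_-,z_+]\times\{s\}$ and two targets $(y,T)$, $(y',T)$ such that
\[
2\le z_+-z_-\le4\ell,\qquad n/2\le T-s\le7n/2,\qquad 0<y'-y\le4\rho n,
\]
and such that $\xi=(y-z_-)/(T-s)$ is $\rho$-flat, $|h(\xi)|\le H+2$ and $k\lambda_\rho\le h(\xi)<(k+1)\lambda_\rho$. We choose $\rho_1$ so that the set $\{|h|\le H+4\}$ is at distance more than $200\rho_1$ from $\{0,1\}$. Then every vertex of the window reaches $y,y+1,y'$ and $y'+1$ at time $T$. Vertices of the window, and targets, will be denoted by their positions.

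The \emph{trapezoid} of the frame is the set of vertices reachable from the window by time $T$. The frame is \emph{open} for $(\theta,\theta')\in\R^2$ if all weights in its trapezoid are at most $n^{0.45}$ and
\begin{enumerate}[label=(O\arabic*)]
\item some $z\in(z_-,z_+)$ satisfies $D_y(z_-)>\theta>D_y(z)$ and $D_{y'}(z)>\theta'>D_{y'}(z_+)$;
\item every $p\in(z_-,z_+)$ satisfies
\[
L(p,y+1)+\theta\le L(z_-,y)+\ell^3,\qquad L(p,y')-\theta'\le L(z_+,y'+1)+\ell^3 .
\]
\end{enumerate}
The \emph{capacity} of the frame is the Lebesgue measure of the set of such $(\theta,\theta')$. It depends only on the weights in the trapezoid. Backward frames are defined through the symmetry $(x,s)\mapsto(-x,-s)$, which reverses paths and preserves directions.

\begin{lemma}\label{lem:frames}
On $\cL_n$, each knot gives a frame with window at time $b+\ell+1$ and targets $y,y'$, and a backward frame with window at time $b-\ell-1$ and targets $(x'+1,0)$, $(x+1,0)$. Both windows lie within $4\ell$ of $v$, and both capacities are at least $\ell^{-2}$. The types $(\rho,k)$ and $(\rho',k')$ of the two frames satisfy $|k\lambda_\rho-k'\lambda_{\rho'}|\le C\eta$.
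\end{lemma}
\begin{proof}
Put $u_0=u(x,y)$. By (K1), the vertices $u_0$, $v$, $u$ and $v(x',y'+1)$ have times within $\ell$ of $b$. The symmetry reverses this list and exchanges the two constructions, so we only treat the forward frame.

Let $z_-,z,z',z_+$ be the positions at time $s=b+\ell+1$ of
\[
\Gamma(x,y),\qquad\Gamma(x+1,y+1),\qquad\Gamma(x,y'),\qquad\Gamma(x+1,y'+1).
\]
The middle two pass through $v$, and the outer two pass through $u_0$ and $u$. Hence $z_-<z\le z'<z_+\le z_-+4\ell$. The claims about the types follow from (K3) and (K4).

Take $\theta\in(D_y(x+1,0),D_y(x,0))$ and $\theta'\in(D_{y'}(x+1,0),D_{y'}(x,0))$. By \eqref{eq:M}, these pairs form a rectangle of area $M(x,y)M(x,y')\ge\ell^{-2}$. By \eqref{eq:mono},
\begin{gather*}
D_y(z_-)\ge D_y(x,0)>\theta>D_y(x+1,0)\ge D_y(z),\\
D_{y'}(z)\ge D_{y'}(z')\ge D_{y'}(x,0)>\theta'>D_{y'}(x+1,0)\ge D_{y'}(z_+).
\end{gather*}
This is (O1).

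The geodesics from $u_0$ and from $u$ to the targets $y+1$ and $y'$ all pass through $v$. By (K2), each collects weight at most $3\ell^2$ before time $s$. Every $p$ in the window is reachable from $u_0$ or from $u$, because $u_0$ reaches $z_-$ and $z$ while $u$ reaches $z$ and $z_+$. Since weights are non-negative,
\[
L(p,y+1)\le L(z,y+1)+3\ell^2,\qquad L(p,y')\le L(z',y')+3\ell^2 .
\]
The geodesics $\Gamma(x,y)$ and $\Gamma(x,y+1)$ agree until $u_0$. So (K2) also gives
\[
\theta<D_y(x,0)\le L(z_-,y)-L(z,y+1)+3\ell^2 .
\]
In the same way $-\theta'\le L(z_+,y'+1)-L(z',y')+3\ell^2$. Adding these bounds gives (O2).
\end{proof}

Let $a(r;\rho,k)$ be the expected total capacity of the frames of type $(\rho,k)$ with $(z_-,s)=(0,0)$ and $T=r$.

\begin{lemma}\label{lem:cap}
For every type, $\sum_ra(r;\rho,k)\le\ell^{6A+4}\,\Phi\,\lambda_\rho$.
\end{lemma}
\begin{proof}
Let $d=\lceil4\rho n\rceil$. Consider the frames of type $(\rho,k)$ with $T=4n$ and $0\le y<d$, and note that they have $y'<2d$. By translation invariance, their expected total capacity is $d\sum_ra(r;\rho,k)$.

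Given $(y,y',\theta,\theta')$, define the \emph{gap} to be the set of vertices $q$ that reach $y,y+1,y',y'+1$ and satisfy $D_y(q)<\theta$ and $D_{y'}(q)>\theta'$. An open frame is \emph{sealed} if the gap has no vertex at any time $\le s-5\ell$.

\emph{Few frames are sealed.} Fix $(y,y',\theta,\theta')$. By (O1), an open frame has a gap vertex in its window. So the times of any two sealed frames differ by less than $5\ell$. By \eqref{eq:mono}, a gap vertex at time $s$ lies in the window of every open frame at that time. Hence at most $80\ell^3$ frames are sealed.

\emph{An open frame can be sealed.} Condition on the trapezoid of a frame that is open for $(\theta,\theta')$. Let $w_-=(z_--1,s-1)$ and $w_+=(z_+,s-1)$. Consider the event that
\begin{itemize}[nosep]
\item $\omega_{w_-}$ and $\omega_{w_+}$ lie in $[2\ell^3,4\ell^3]$;
\item the other weights in $[z_--5\ell,z_+]\times[s-5\ell,s-1]$ sum to at most $\ell^3$;
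\item the remaining weights of $\cB_n$ outside the trapezoid are at most $n^{0.45}$.
\end{itemize}
By \eqref{eq:A} and Markov's inequality, it has conditional probability at least $\frac12(2\ell^3)^{-2A}$. It implies $\cL_n$, and we claim that it seals the frame.

Suppose $q$ is a gap vertex at a time $\le s-5\ell$. Let $q_1\le q_2$ be the positions of $\Gamma(q,y+1)$ and $\Gamma(q,y')$ at time $s-5\ell$, and let $p_1\le p_2$ be their positions at time $s$. By \eqref{eq:mono}, $D_y<\theta$ along the first geodesic and $D_{y'}>\theta'$ along the second. So (O1) forces $z_-<p_1\le p_2<z_+$. In particular both geodesics avoid $w_\pm$, and each collects at most $\ell^3$ during $[s-5\ell,s-1]$.

If $q_1<z_-$, then $q_1$ reaches $w_-$, from which one can step to $z_-$. By (O2),
\[
L(q_1,y)\ge2\ell^3+L(z_-,y)\ge\ell^3+L(p_1,y+1)+\theta\ge L(q_1,y+1)+\theta,
\]
which contradicts $D_y(q_1)<\theta$. Otherwise $z_-\le q_2<z_+$, so $q_2$ reaches $w_+$. Then
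\[
L(q_2,y'+1)\ge2\ell^3+L(z_+,y'+1)\ge\ell^3+L(p_2,y')-\theta'\ge L(q_2,y')-\theta',
\]
which contradicts $D_{y'}(q_2)>\theta'$. This proves the claim.

Let $\Theta$ be the sum over $y,y'$ of the measure of the set of $(\theta,\theta')$ for which at least one of our frames is open. The last two steps and Fubini's theorem give
\begin{equation}\label{eq:seal}
d\sum_ra(r;\rho,k)\le C\ell^{6A+3}\,\E[\Theta;\cL_n].
\end{equation}

\emph{The range of $(\theta,\theta')$.} We show that $\Theta\le C\Phi^2$ on $\cG_n$. For $j\in\{-1,0,1\}$ put $\Delta_j=D_{2jd,\,2(j+1)d}$. On $\cG_n$, the value $\Delta_j(p)$ is within $2\Phi$ of a deterministic main term. This term is $-2d$ times the average of $h$ over the directions from $p$ to $[2jd,2(j+1)d]\times\{4n\}$. As $h$ is non-increasing,
\begin{equation}\label{eq:Delta}
\Delta_{-1}(p)-4\Phi\le\Delta_0(p)\le\Delta_1(p)+4\Phi .
\end{equation}
Put $\beta=-2dk\lambda_\rho$. Since $d\lambda_\rho=O(\Phi)$, flatness gives a constant $C_2$ such that $|\Delta_j(z)-\beta|\le C_2\Phi$ for all three $j$ and every vertex $z$ in any of our windows.

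As $x$ varies, the main term of $\Delta_0(x,0)$ sweeps the interval $[-2d(H+3),2d(H+3)]$ in steps of size $O(1)$. So there are deterministic $x_-$ and $x_+$ at which it is within $\Phi$ of $\beta+(C_2+8)\Phi$ and of $\beta-(C_2+8)\Phi$ respectively. By the choice of $\rho_1$, both points reach all of $[-2d,4d]\times\{4n\}$. By \eqref{eq:Delta}, every window vertex $z$ satisfies
\[
\Delta_1(x_-,0)>\Delta_1(z),\qquad\Delta_{-1}(x_+,0)<\Delta_{-1}(z).
\]
By \eqref{eq:mono}, the first inequality forces the geodesic from $(x_-,0)$ to the target $2d$ to pass to the left of $z$. The geodesic from $(x_-,0)$ to any target $y+1\le2d$ then does the same, and so $D_y(x_-,0)\ge D_y(z)$. Symmetrically, $D_y(x_+,0)\le D_y(z)$ for $0\le y<2d$.

By (O1), $\theta$ therefore lies in $[D_y(x_+,0),D_y(x_-,0)]$, and $\theta'$ lies in the corresponding interval for $y'$. The lengths of these intervals telescope:
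\[
\sum_{y=0}^{2d-1}\big(D_y(x_-,0)-D_y(x_+,0)\big)=\Delta_0(x_-,0)-\Delta_0(x_+,0)\le C\Phi .
\]
Thus $\Theta\le C\Phi^2$ on $\cG_n$. On $\cL_n$ we always have $\Theta\le n^7$. By Lemma \ref{lem:conc}, $\E[\Theta;\cL_n]\le C\Phi^2$. Insert this in \eqref{eq:seal} and use $\Phi/d\le\lambda_\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Distinct knots give distinct pairs of frames in Lemma \ref{lem:frames}. So, on $\cL_n$, $\Knot_T$ is at most $\ell^4$ times the sum of the products of the two capacities over all pairs of frames as in that lemma. The two trapezoids of a pair occupy disjoint time intervals, so their capacities are independent.

There are at most $Cn\ell$ choices for the positions of the two windows. The pair $(b,T)$ is determined by the heights of the two trapezoids. Lemma \ref{lem:cap} therefore gives
\[
\sum_{T=3n}^{4n}\E[\Knot_T;\cL_n]\le Cn\,\ell^{12A+13}\,\Phi^2\sum_{\rho,\rho'}\ \sum_{k,k':\,|k\lambda_\rho-k'\lambda_{\rho'}|\le C\eta}\lambda_\rho\lambda_{\rho'} .
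\]
There are $O(1/\lambda_\rho)$ possible values of $k$, and for each of them $O(\eta/\lambda_{\rho'})$ values of $k'$. The double sum is thus $O(\eta\log^2n)$.

Now take expectations in Lemma \ref{lem:stair} and average over $T$. By translation invariance and Proposition \ref{prop:bad},
\[
\P(\Late_n(0))\le\P(\cG_n^c\cup\cN_n^c)+CKn^{-\kappa}+CK\ell^{12A+13}\,\frac{\Phi^2}{n}\,\eta\log^2n .
\]
Here $\Phi^2/n=\log^4n$, $\eta\le n^{-\alpha/5}$ and $\ell^{12A+13}\le Cn^{\alpha/10}$. So the right side is $O(n^{-c})$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:conc}}\label{app:conc}

We start with a counting bound of the kind used in \cite{Mar04}. Let $X_{i,j}\ge0$, $1\le i,j\le N$, be random variables such that the families $(X_{i,j})_j$ are independent for different $i$, and $\P(X_{i,j}>t)\le\pi(t)$. A \emph{chain} is a sequence of sites along which $i$ increases strictly and $j$ weakly. Let $N_t$ be the length of the longest chain whose entries all exceed $t$. Then
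\begin{equation}\label{eq:chain}
\P(N_t\ge k)\le\binom Nk\binom{2N}k\pi(t)^k\le\Big(\frac{2e^2N^2\pi(t)}{k^2}\Big)^k .
\end{equation}
Summing over $k$ gives $\E N_t\le CN\sqrt{\pi(t)}$. Hence
\begin{equation}\label{eq:chainE}
\E\max_{\text{chains}}\sum X_{i,j}\le CN\int_0^\infty\sqrt{\pi(t)}\,dt .
\end{equation}
Our paths are chains, with time as the index $i$, and for the weights we may take $\pi(t)=1\wedge Ct^{-5}$.

Let $\tilde\omega=\omega\wedge n^{0.45}$, with passage times $\tilde L$. By \eqref{eq:chain}, with overwhelming probability $N_t\le Cnt^{-5/2}+\log^2n$ in $\cB_n$ for all dyadic $t\in[1,n^{0.45}]$. On this event, which we call $E$, every path in $\cB_n$ satisfies $\sum\tilde\omega_p^2\le V:=Cn$.

If $\Gamma$ is a maximizer for $\tilde L=\tilde L(p,q)$ in $\omega$, then $\tilde L(\omega)-\tilde L(\omega')\le\sum_{v\in\Gamma}\tilde\omega_v\mathbf 1\{\omega_v\ne\omega'_v\}$. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Tal95} therefore gives
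\[
\P(\tilde L\le b)\,\P\big(\tilde L\ge b+t\sqrt V,\ E\big)\le e^{-t^2/4}\qquad\text{for all }b\in\R,\ t>0 .
\]
Take $t=\log n$. With overwhelming probability, all the variables $\tilde L(p,q)$ in $\cB_n$ are within $C\sqrt n\log n$ of their medians. Since $0\le\tilde L\le n^2$, the same holds with means in place of medians. By \eqref{eq:chainE},
\[
\E\max_{p,q}(L-\tilde L)\le Cn\int_{n^{0.45}}^\infty t^{-5/2}\,dt\le\sqrt n .
\]
Put $Z_n=\max_{p,q\in\cB_n}|L(p,q)-\E L(p,q)|$. We conclude that $\E Z_n\le C\sqrt n\log n$, and that with overwhelming probability either $\cL_n$ fails or $Z_n\le C\sqrt n\log n$.

It remains to compare the mean with $g$. Split a path of duration $2N$ at time $N$ and use the concavity \eqref{eq:concave}. This gives
\[
F_{2N}(2y)\le\max_z\big(F_N(z)+F_N(2y-z)\big)+2\E Z_N\le2F_N(y)+C\sqrt N\log(2N).
\]
Iterating, $Ng(y/N)\le F_N(y)+C\sqrt N\log(2N)$. Superadditivity gives $F_N(y)\le Ng(y/N)+\E\omega_p$. This proves the first claim of the lemma. The second follows because $\P(\cL_n^c)\le Cn^{2-2.25}$. \qed

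\section{Proof of Lemma \ref{lem:holder}}\label{app:holder}

Here we use the ordinary coordinates of $\Z^2$. Let $G(m,k)$ be the passage time between opposite corners of an array with $m$ columns and $k$ rows, and let $\Gamma$ be its geodesic. Put $\tilde g(a)=\lim_k k^{-1}\E G(\lfloor ak\rfloor,k)$. Since $g(\xi)=(1-\xi)\tilde g(\xi/(1-\xi))$, it suffices to treat $\tilde g$. We keep $m/k$ in a compact subset of $(0,\infty)$.

For $1\le i<m$, insert an independent column between columns $i$ and $i+1$. Let $Y_i\ge0$ be the resulting increase of the passage time. For every $i$,
\[
\E Y_i=\E G(m+1,k)-\E G(m,k)=:e_m .
\]

\emph{A moment bound.} Let $q=21/20$. We claim that
\begin{equation}\label{eq:mom}
\sum_{i<m}\E Y_i^q\le Cm .
\end{equation}
In law, $Y_i$ is the loss caused by deleting column $i+1$ from an $(m+1)\times k$ array, and we may use the same array for all $i$. Suppose its geodesic occupies rows $j,\dots,j+l$ of column $i+1$. Rerouting it through column $i$ bounds the loss by
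\[
S_l(i,j)=\omega_{i+1,j}+\sum_{t=1}^l(\omega_{i+1,j+t}-\omega_{i,j+t}).
\]
Let $X_{i,j}=\sup_{l\ge0}(|S_l(i,j)|^q-l)$. By the inequalities of Doob and Rosenthal, $\E\max_{l\le R}|S_l|^5\le CR^{5/2}$. Summing over dyadic $R\ge t$ gives
\[
\P(X_{i,j}>t)\le Ct^{5/2-5/q}\le Ct^{-9/4},\qquad t\ge1 .
\]
The $q$-th power of the loss is at most $l+X_{i,j}$. The numbers $l$ sum to at most $k$, and the sites $(i,j)$ form a chain. Applying \eqref{eq:chainE} to even and to odd $i$ separately proves \eqref{eq:mom}.

\emph{The gain is local.} Fix a large integer $r$ and let $\sigma=r^{1/(2A)}$. For $r\le i\le m-r$, let $p_-$ be the heaviest of the last $r$ vertices of $\Gamma$ in columns $\le i$. Let $p_+$ be the heaviest of the next $r$ vertices. Let $Y_i'\in[0,Y_i]$ be the increase obtained when the new path is required to pass through $p_-$ and $p_+$.

For $p\in\{p_-,p_+\}$, let $U_p$ be the maximal weight of a path in the enlarged array that avoids $p$, minus $G(m,k)$. If $Y_i'<Y_i$, then $Y_i=U_p$ for one of these two vertices. Raising $\omega_p$ preserves $\Gamma$ and $p$, and lowers $U_p$ at unit rate. Lemma \ref{lem:raise}, summed over the possible values of $\Gamma$ and $p$, gives
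\[
\P\big(0\le U_p\le\sqrt\sigma,\ \omega_p\ge\sigma\big)\le C\sigma^{-1/2}.
\]
Together with Lemma \ref{lem:heavy}, this yields
\[
\P(Y_i'<Y_i)\le\P(Y_i>\sqrt\sigma)+C\sigma^{-1/2}+2e^{-\sqrt r}.
\]
By \eqref{eq:mom} and H\"older's inequality, $\sum_i\E(Y_i-Y_i')\le Cmr^{-\alpha}$ for some $\alpha=\alpha(A)\in(0,1]$.

\emph{Local gains add.} Insert columns simultaneously at all $i\in[r,m-r]$ in one residue class modulo $2r$. The pieces of $\Gamma$ from $p_-$ to $p_+$ occupy disjoint sets of columns, so the passage time increases by at least the sum of the corresponding $Y_i'$. Summing over the $2r$ classes gives
\[
2r\,\big(\E G(m+\lceil m/2r\rceil,k)-\E G(m,k)\big)\ge(m-2r)e_m-Cmr^{-\alpha}.
\]
Divide by $k$ and average over $m\in[ak,(a+\epsilon)k]$. Let $k\to\infty$ and then $\epsilon\downarrow0$. With $\tilde g'_+$ denoting the right derivative, we obtain
\[
2r\,\big(\tilde g(a+a/2r)-\tilde g(a)\big)\ge a\,\tilde g'_+(a)-Cr^{-\alpha}.
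\]
By concavity, the left side is at most $\frac a2\big(\tilde g_+'(a)+\tilde g_+'(a+a/4r)\big)$. Hence
\[
0\le\tilde g_+'(a)-\tilde g_+'(a+a/4r)\le Cr^{-\alpha}
\]
for all large $r$, uniformly for $a$ in compact subsets of $(0,\infty)$. So $\tilde g'_+$ is locally $\alpha$-H\"older, and in particular $\tilde g$ is differentiable. \qed

\end{document}
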